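# Counterexamples to the Colding–Minicozzi frequency conjectures, and manifolds of maximal volume growth without harmonic functions of polynomial growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $n\ge3$ we construct complete metrics on $\mathbb R^n$ with positive Ricci curvature and Euclidean volume growth of two kinds. The first carries a harmonic function of polynomial growth with unbounded frequency, which disproves two conjectures of Colding and Minicozzi. On the second, every harmonic function of polynomial growth is constant. We also show that strong unique continuation can fail at a regular point of a noncollapsed Ricci limit space, answering a question of Deng and Zhao.

## 1. Introduction

Let $M^n$, $n\ge3$, be complete, with $\mathrm{Ric}\ge0$ and asymptotic volume ratio
$$\theta=\lim_{r\to\infty}\frac{\mathrm{Vol}\,B(p,r)}{\omega_nr^n}>0 .$$
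Let $\Gamma_p$ be the minimal Green function with pole $p$, and put $b=(n(n-2)\omega_n\Gamma_p)^{1/(2-n)}$. The *frequency* of a nonzero harmonic function $u$ is $U=D/I$, where [CM1]
$$I(r)=r^{1-n}\int_{b=r}u^2|\nabla b|,\qquad D(r)=r^{2-n}\int_{b\le r}|\nabla u|^2 .$$
Let $\mathcal H_d$ be the space of harmonic functions of polynomial growth of order at most $d$. It is finite dimensional [CM3]. Put $\mathcal H=\bigcup_d\mathcal H_d$.

We consider four problems. The first two are conjectures of Colding and Minicozzi [CM2], quoted in the form given in [X2].

* **(A) Bounded frequency.** Every nonconstant $u\in\mathcal H$ has bounded frequency.
* **(B) Quantitative strong unique continuation.** If $U\le d$ on $[r,2r]$, then $U\le C(n,d,\theta)$ on $(0,r]$.
* **(C) Existence** [X1, Question 1.3]. Must $\mathcal H$ contain a nonconstant function?
* **(D) Unique continuation** [DZ]. Can a nonzero harmonic function on an RCD space vanish to infinite order at a regular point?

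**Previous results.** When the tangent cone at infinity is unique, Xu [X1] proved (A), and (C) has a positive answer by Ding [Di] and Xu [X1]. Under the same hypothesis Huang [Hu] proved
$$\lim_{d\to\infty} d^{1-n}\dim\mathcal H_d=\frac{2\theta}{(n-1)!}. \tag{1}$$
Without that hypothesis, Xu [X2] proved (A) for functions of linear growth and showed that (B) implies a positive answer to (C). Deng and Zhao [DZ] disproved strong unique continuation on $\mathrm{RCD}(K,N)$ spaces with $N\ge4$. Their examples are collapsed, and the vanishing occurs at the singular tip of a horn.

We settle all four problems in every dimension $n\ge3$.

**Theorem 1.** *For every $\theta\in(0,1)$ there is a complete smooth metric on $\mathbb R^n$, with $\mathrm{Ric}>0$ and asymptotic volume ratio $\theta$, that carries a harmonic function of polynomial growth whose frequency is unbounded for every choice of $p$. Both (A) and (B) fail for this function.*

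**Theorem 2.** *For every $\theta\in(0,1)$ there is a complete smooth metric on $\mathbb R^n$, with $\mathrm{Ric}>0$ and asymptotic volume ratio $\theta$, for which the whole space $\mathcal H$ is finite dimensional. There is $\theta_n>0$ such that, for $\theta<\theta_n$, the metric can be chosen so that $\mathcal H$ consists of the constants.*

Thus (1) can fail for every $\theta$ except the Euclidean value $1$. The metrics in Theorems 1 and 2 are bi-Lipschitz to Euclidean space and have quadratic curvature decay.

**Theorem 3.** *There is a complete continuous Riemannian metric on $\mathbb R^n$, smooth with $\mathrm{Ric}>0$ away from $0$, with the following properties.*

1. *It is a noncollapsed pointed Gromov–Hausdorff limit of complete smooth metrics on $\mathbb R^n$ with $\mathrm{Ric}>0$. In particular it defines a noncollapsed $\mathrm{RCD}(0,n)$ space.*
2. *Every tangent cone at every point is $\mathbb R^n$.*
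3. *It carries a global harmonic function $u\not\equiv0$ with $|u(x)|=O(d(0,x)^N)$ as $x\to0$, for every $N$.*

We make no claim about weak unique continuation or about lower bounds on sectional curvature.

**The idea.** Following Agmon [Ag], Mangoubi [Ma] treats a harmonic function as a solution of a second-order ODE with values in functions on the sphere. He shows that the geometry perturbs the log-convexity of the spherical $L^2$ norm through the variation of the volume density and through the Hessian of the distance. He controls both by sectional curvature bounds.

The same two geometric quantities appear in our construction. We freeze the volume density and vary the metric $h(t)$ of the spheres in trace-free directions. Then $h'$ affects the frequency linearly, but affects the radial Ricci curvature only quadratically. A slow deformation can therefore change the frequency by any amount at an arbitrarily small cost in curvature. The main step, Proposition 7, shows that an *exact* harmonic function can be made to follow a path of eigenfunctions, even through eigenvalue crossings.

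Slowly varying cross-sections were used by Perelman [Pe] and Colding–Naber [CN] to produce nonunique tangent cones. Switching between modes and fitting the coefficients to a prescribed solution goes back to Pliś [Pl], Miller [Mi] and Filonov [Fi]. I also recall, without being able to give a reference, announcements attributed to OpenAI that use mode exchange on such cross-sections to exceed the Euclidean value of $\dim\mathcal H_d$. No result of that kind is used here.

## 2. Setting

Let $m=n-1$ and $\Sigma=S^m$, with round metric $h_0$ and Riemannian measure $\mu$. Let $E_k$ be the space of spherical harmonics of degree $k$, with eigenvalue $\Lambda_k=k(k+n-2)$.

A function on $\Sigma$ is *regular* if $0$ is a regular value. Regular functions are dense in $E_k$, by parametric transversality applied to $(Y,\omega)\mapsto Y(\omega)$.

Identify $\mathbb R^n\setminus\{0\}$ with $\mathbb R\times\Sigma$ by $x=e^t\omega$. For tensors on the cylinder, $O(\delta)$ means that each $C^j$ norm with respect to $dt^2+h_0$ is at most $C_j\delta$.

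### Background metrics

A *profile* is a smooth function $c:\mathbb R\to(0,1)$ with $c'<0$, $c(-\infty)=1$ and $c_\infty:=c(+\infty)>0$. Put
$$\rho(t)=\int_0^tc,\qquad a=(n-2)c,\qquad r(t)=\int_{-\infty}^te^{\rho},\qquad g_c=e^{2\rho}(dt^2+h_0).$$
Then $g_c=dr^2+f^2h_0$, where $f=e^\rho$ and $df/dr=c$. Its asymptotic volume ratio is $c_\infty^{n-1}$.

The profile is *capped* if $c=-\tanh t$ near $-\infty$. In that case $g_c$ is a round metric in stereographic coordinates near $0$, so it is smooth on $\mathbb R^n$.

More generally, let $g=e^{2\rho}(dt^2+h(t))$, where every $h(t)$ has Riemannian measure $\mu$. Then
$$e^{2\rho}\Delta_gv=v_{tt}+av_t+\Delta_{h(t)}v. \tag{2}$$
Suppose $h^{\pm1}=O(1)$ and $h'=O(\varepsilon)$. Since $\mathrm{tr}_hh'=0$, the Gauss–Codazzi equations and the conformal change formula give
$$\begin{aligned}
\mathrm{Ric}_g(\partial_t,\partial_t)&=-(n-1)c'-\tfrac14|h'|_h^2,\\
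\mathrm{Ric}_g(\partial_t,\cdot)|_{T\Sigma}&=O(\varepsilon),\\
\mathrm{Ric}_g|_{T\Sigma}&=\mathrm{Ric}_h-\big((n-2)c^2+c'\big)h+O(\varepsilon).
\end{aligned}\tag{3}$$
In particular, $\mathrm{Ric}_{g_c}>0$.

### The radial equation

Let $\lambda(t)>0$ be smooth, and consider positive solutions of
$$A''+aA'=\lambda A. \tag{4}$$
The logarithmic derivative $\gamma=A'/A$ satisfies
$$\gamma'=\lambda-a\gamma-\gamma^2=-(\gamma-\gamma_+)(\gamma-\gamma_-),\qquad \gamma_\pm=-\tfrac a2\pm\sqrt{\tfrac{a^2}4+\lambda}. \tag{5}$$
We need three facts.

**(R1)** *If $\gamma$ exists on $[t-1,t+1]$, then $|\gamma(t)|\le4(n+\max_{[t-1,t+1]}\sqrt\lambda)$.* Beyond this bound $\gamma'\le-\gamma^2/2$, which forces blow-up within unit time in one direction.

**(R2)** *On $\mathbb R$ there is a positive solution with $\gamma>0$, and another with $\gamma<0$.* The solution with $A(t_0)=1$ and $A'(t_0)=0$ decreases before $t_0$ and increases after it. Let $t_0\to\mp\infty$ and use (R1) to extract a limit of $\gamma$ with a weak sign. The limit has no zero, since $\gamma'=\lambda>0$ at a zero.

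**(R3)** *If $\gamma>0$, then $\gamma-\gamma_+$ is damped forward in time. If $\gamma<0$, then $\gamma-\gamma_-$ is damped backward in time.* Precisely, in the two cases,
$$(\gamma-\gamma_+)'=-(\gamma-\gamma_-)(\gamma-\gamma_+)-\gamma_+',\qquad \gamma-\gamma_->|\gamma_-|,$$
$$(\gamma-\gamma_-)'=(\gamma_+-\gamma)(\gamma-\gamma_-)-\gamma_-',\qquad \gamma_+-\gamma>\gamma_+ .$$

## 3. Paths of eigenfunctions

A *$\kappa$-path* is a smooth family $(h_s,\varphi_s,\lambda_s)$, $0\le s\le5$, such that:

* $h_s$ is a metric on $\Sigma$ with measure $\mu$ and $\mathrm{Ric}_{h_s}>(n-2)\kappa^2h_s$;
* $-\Delta_{h_s}\varphi_s=\lambda_s\varphi_s$, with $\varphi_s\not\equiv0$ and $\lambda_s>0$;
* on each of $[0,2]$ and $[3,5]$ the family is constant, $h_s=h_0$, and $\varphi_s$ is regular.

The eigenvalue need not be simple. Paths can be reversed and, after reparametrization, concatenated.

**Lemma 4.** *There are a smooth family of metrics $H_\tau$, $\tau\ge0$, with $H_0=h_0$, numbers $\tau_k\to0$, numbers $0<\kappa_1<\kappa_2<\cdots\to1$, and $c_0>0$ with the following property. For $k\ge1$, any regular $Y\in E_k$ and $Y'\in E_{k+1}$ are joined by a $\kappa_k$-path with $h_s\in\{H_\tau:\tau\le\tau_k\}$ and $\lambda_s\ge c_0k^2$.*

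*Proof.* Consider the ellipsoid metrics
$$e_\tau=q^2d\vartheta^2+\sin^2\vartheta\,g_{S^{m-1}},\qquad q=(1+\tau\sin^2\vartheta)^{1/2}.$$
They have positive curvature. For each $l\ge0$ fix a nonzero spherical harmonic $P_l$ of degree $l$ on $S^{m-1}$. The space $V_l$ of functions $F(\vartheta)P_l$ reduces $\Delta_{e_\tau}$. On it the Rayleigh quotient is
$$\frac{\int_0^\pi\big(q^{-2}F'^2+l(l+m-2)F^2/\sin^2\vartheta\big)\,q\sin^{m-1}\vartheta\,d\vartheta}{\int_0^\pi F^2q\sin^{m-1}\vartheta\,d\vartheta}.$$

The eigenvalues in $V_l$ are simple. Indeed, for two eigenfunctions with the same eigenvalue, the Wronskian $q^{-1}\sin^{m-1}\vartheta\,(F_1F_2'-F_2F_1')$ is constant and vanishes at the poles. Hence these eigenvalues and their eigenfunctions depend smoothly on $\tau$.

Let $\sigma_k(\tau)$ be the lowest eigenvalue in $V_k$, and let $z_j(\tau)$ be the $j$-th positive eigenvalue in $V_0$. Then
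$$\sigma_k(0)=\Lambda_k<\Lambda_{k+1}=z_{k+1}(0),\qquad \sigma_k(\tau)\ge k^2 .$$
Test functions supported in $[\pi/4,3\pi/4]$ give $z_j(\tau)\le C_j/(1+\tau)$. So there is a first $\tau_k>0$ with $\sigma_k(\tau_k)=z_{k+1}(\tau_k)$.

Fix $\tau>0$. Since $\int_0^\pi q>\pi$, some compact subinterval of $(0,\pi)$ has $e_\tau$-length $\ell>\pi$. Dirichlet bracketing and the eigenvalue asymptotics for a regular Sturm–Liouville problem give
$$\limsup_{j\to\infty} z_j(\tau)/j^2\le\pi^2/\ell^2<1.$$
Thus $z_{k+1}(\tau)<\sigma_k(\tau)$ for large $k$. This proves $\tau_k\to0$.

Rescale $e_\tau$ to have volume $\mu(\Sigma)$. By Moser's theorem [Mo], pulling back by a smooth isotopy gives metrics $H_\tau$ with measure $\mu$ and $H_0=h_0$. The path has five pieces:

1. Move in $E_k\setminus\{0\}$ from $Y$ to the eigenfunction of $\sigma_k(0)$.
2. Follow that eigenfunction from $\tau=0$ to $\tau_k$.
3. Rotate it, within the common eigenspace, to the eigenfunction of $z_{k+1}(\tau_k)$.
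4. Follow the latter back to $\tau=0$.
5. Move in $E_{k+1}\setminus\{0\}$ to $Y'$.

Reparametrize so that the path is stationary near the junctions.

The metrics with $\tau\le\max_k\tau_k$ form a compact family of positive curvature. The min–max principle gives $\lambda_s\ge c_0k^2$. Finally, $H_\tau\to h_0$ smoothly as $\tau\to0$, so $\kappa_k$ can be chosen as stated. ∎

By concatenation, any two regular spherical harmonics of degrees at least $k$ are joined by a $\kappa_k$-path in the same compact family of metrics.

## 4. Exact harmonic functions along a path

For a fixed path, write $\Delta_s,\nabla_s$ for the operators of $h_s$, and use a dot for $\partial_s$. The first lemma removes the leading error without changing the volume form.

**Lemma 5.** *There are smooth families of mean-zero functions $\psi_s$ and trace-free $h_s$-symmetric endomorphisms $Q_s$, vanishing for $s\notin[2,3]$, such that*
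$$(\Delta_s+\lambda_s)\psi_s+\mathrm{div}_\mu(Q_s\nabla_s\varphi_s)=-\dot\varphi_s. \tag{6}$$

*Proof.* Fix $s_0$ and let $F=\ker(\Delta_{s_0}+\lambda_{s_0})$. We claim that the $L^2$ projections to $F$ of the functions $\mathrm{div}_\mu(Q\nabla\varphi_{s_0})$, with $Q$ symmetric and trace-free, fill $F$.

Suppose $\chi\in F$ is orthogonal to all of them. Then the symmetric product $d\varphi_{s_0}\odot d\chi$ is pointwise a multiple of $h_{s_0}$. Since $m\ge2$, we can evaluate it on a nonzero vector in $\ker d\varphi_{s_0}$, so the multiple is zero. Hence $d\chi=0$ on the nonempty open set $\{d\varphi_{s_0}\ne0\}$. The eigenvalue equation gives $\chi=0$ there, and unique continuation [Ar] gives $\chi\equiv0$. This proves the claim.

Choose $Q^1,\dots,Q^d$ whose images form a basis of $F$. Extend them to smooth trace-free $h_s$-symmetric families $Q^i_s$. The map
$$(\psi,\alpha)\mapsto(\Delta_s+\lambda_s)\psi+\sum_i\alpha_i\,\mathrm{div}_\mu(Q^i_s\nabla_s\varphi_s)$$
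is an isomorphism $(C^{2,1/2}\cap F^\perp)\times\mathbb R^d\to C^{0,1/2}$ at $s_0$, hence also for nearby $s$.

This solves (6) locally in $s$. The solution is smooth by elliptic regularity, and it vanishes whenever $\dot\varphi_s\equiv0$. Patch the local solutions by a partition of unity in $s$. Since $\int\varphi_s\,d\mu=0$, integrating (6) gives $\int\psi_s\,d\mu=0$. ∎

The second lemma absorbs an error into the metric.

**Lemma 6.** *Let $\hat g=dt^2+h(t)$, where each $h(t)$ has measure $\mu$. Let $v=A(t)w$ with $A>0$, and put $\xi=A^{-1}dv$. Suppose that*
$$v_{tt}+av_t+\Delta_{h(t)}v=A\,\mathrm{div}_\mu X,$$
*where $X=O(\delta)$ is tangent to $\Sigma$. Suppose also that, on $\operatorname{supp}X$, the tensors $\hat g^{\pm1}$ and $\xi$ are $O(1)$ and $|\xi|$ is bounded below. If $\delta$ is small, there is a metric $G=\hat g+O(\delta)$, equal to $\hat g$ off $\operatorname{supp}X$, such that $v$ is harmonic for $e^{2\rho}G$.*

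*Proof.* Raise indices with $\hat g$ and put
$$S=-\frac{X\otimes\xi^\sharp+\xi^\sharp\otimes X}{|\xi|^2}+\frac{\xi(X)\,\xi^\sharp\otimes\xi^\sharp}{|\xi|^4},$$
extended by zero. Then $S$ is symmetric, $S=O(\delta)$ and $S\xi=-X$. So $\sigma=\hat g^{-1}+S$ satisfies
$$\mathrm{div}_{dt\,d\mu}\big(e^{(n-2)\rho}\sigma\,dv\big)=0 .$$
Define $G=(\det\sigma)^{1/(n-2)}\sigma^{-1}$, with determinants taken relative to $\hat g$. Then $\sqrt{\det G}\,G^{-1}=\sigma$, so the last equation is the Laplace equation of $e^{2\rho}G$. ∎

**Proposition 7.** *Fix a $\kappa$-path. For all sufficiently large $L$ the following holds. Suppose that:*

* *$J\subset\{L\le|t|\le L^{5/4}\}$ is a closed interval of length $5L$, and $s=(t-\min J)/L$;*
* *$c$ is a profile with $c\le\kappa$ and $c'=-|t|^{-3/2}$ on $J$;*
* *$A>0$ solves (4) on $J$ with $\lambda=\lambda_s$, and $A'$ has no zero.*

*Then there are a smooth metric $G$ and a smooth function $w$ on $J\times\Sigma$ such that:*

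1. *$e^{2\rho}G$ has positive Ricci curvature, and $Aw$ is harmonic for it.*
2. *$G=dt^2+h_0$ and $w=\varphi_s$ for $s\notin[1,4]$.*
3. *For $s\in[1,4]$, with $\pm$ the sign of $A'$,*
$$G=dt^2+h_s+O(1/L),\qquad w=\varphi_s+O(1/L),\qquad \gamma=\gamma_\pm+O(1/L).$$

*The threshold for $L$ and all constants depend only on the path and $\kappa$.*

*Proof.* Put $\varepsilon=1/L$. The $t$-derivatives of $a$, $\lambda$ and $\gamma_\pm$ are $O(\varepsilon)$. By (R1) and (R3), $|\gamma-\gamma_\pm|\le C\varepsilon$ for $s\in[1,4]$. Equation (5) and its derivatives then give $\gamma'=O(\varepsilon)$ there. In particular $|\gamma|$ is bounded below there, and $\beta=2\gamma+a$ satisfies $\beta=O(1)$ and $\beta'=O(\varepsilon)$.

**Step 1: an approximate solution.** Put
$$h(t)=h_s\big(e^{-\varepsilon\beta Q_s}\,\cdot\,,\cdot\big),\qquad w_0=\varphi_s+\varepsilon\beta\psi_s .$$
Since $Q_s$ is trace-free, $h(t)$ has measure $\mu$. Also $h'=O(\varepsilon)$. By (4), the right side of (2) for $v=Aw$ equals $A\,Pw$, where
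$$Pw=w_{tt}+\beta w_t+\mathrm{div}_\mu\big(e^{\varepsilon\beta Q_s}\nabla_sw\big)+\lambda_sw .$$
By (6),
$$Pw_0=\varepsilon\beta\big[\dot\varphi_s+(\Delta_s+\lambda_s)\psi_s+\mathrm{div}_\mu(Q_s\nabla_s\varphi_s)\big]+O(\varepsilon^2)=O(\varepsilon^2).$$
Moreover $Pw_0=0$ for $s\notin[2,3]$.

**Step 2: the degenerate set.** Lemma 6 cannot be applied near the compact set
$$Z=\{(s,\omega):\varphi_s(\omega)=0,\ d_\Sigma\varphi_s(\omega)=0\}\subset(2,3)\times\Sigma .$$
We recall why its slices $Z_s$ are small. At a point of $Z_s$, the function $\varphi_s$ vanishes to a finite order $d\ge2$ [Ar], and its leading Taylor polynomial is harmonic. Some derivative of order $d-2$ of this polynomial is a nonzero harmonic quadratic, whose Hessian has rank at least two. So the nearby zeros of order $d$ lie in a submanifold of codimension two.

It follows that the closed set $Z_s$ has zero $(m-1)$-dimensional measure. Therefore $\mu(Z_s)=0$ and $\Sigma\setminus Z_s$ is connected.

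We next construct a smooth function $p(s,\omega)$, independent of $L$, with
$$\tfrac12\le p\le2,\qquad(\Delta_s+\lambda_s)p<-2\ \text{ on }Z. \tag{7}$$
Fix $s_0$. Take a smooth $F$ with $0\le F\le1$, equal to $1$ near $Z_{s_0}$, and with very small $L^m$ norm. Let $\bar F$ be its mean, and let $q$ be the mean-zero solution of $-\Delta_{s_0}q=F-\bar F$. The $W^{2,m}$ estimate makes $\|q\|_\infty$ as small as we wish, and we may assume $\bar F\le\frac12$.

Then $p=1+(4\lambda_{s_0}+6)q$ lies in $[\frac12,2]$, and $(\Delta_{s_0}+\lambda_{s_0})p\le-3$ near $Z_{s_0}$. Since $Z$ is compact, (7) holds for $s$ near $s_0$. A partition of unity in $s$ gives (7) globally.

**Step 3: removing the error near $Z$.** By (7), there is a smooth $W(s,\omega)\ge0$, vanishing near $Z$, with $(\Delta_s+\lambda_s-W)p\le-2$ everywhere. For large $L$,
$$(P-W)p\le-1\quad\text{on }\Omega=\{1\le s\le4\}.$$
Thus $P-W$ has a positive strict supersolution. It follows that the Dirichlet problem
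$$(P-W)\zeta=-Pw_0\ \text{ in }\Omega,\qquad\zeta=0\ \text{ on }\partial\Omega$$
has a unique solution, and that $|\zeta|\le p\,\|Pw_0\|_\infty$. Schauder estimates on pieces of unit length give $\zeta=O(\varepsilon^2)$.

Choose $\chi\in C_c^\infty((1,4))$ equal to $1$ near $[2,3]$. Choose a smooth $\eta(s,\omega)$ vanishing near $Z$, with $\int_\Sigma\eta\,d\mu=1$ for each $s$. Put
$$w=w_0+\chi(s)\Big(\zeta-\eta\int_\Sigma\zeta\,d\mu\Big).$$
Then $Pw=O(\varepsilon^2)$. The function $w$ has mean zero on each slice, and hence so does $Pw$.

On a fixed neighbourhood of $Z$ we have $\chi=1$ and $\eta=W=0$, so $Pw=0$ there. In the variables $(s,\omega)$, the support of $Pw$ therefore lies in a compact set $K\subset((1,4)\times\Sigma)\setminus Z$ that is independent of $L$.

**Step 4: absorbing the remaining error.** We use the following standard fact. Let $V\subset\Sigma$ be open and connected, and let $K_0\subset V$ be compact. Then $\mathrm{div}_\mu$ has a linear right inverse on mean-zero functions supported in $K_0$, bounded in every $C^j$, whose values are supported in a fixed compact set $K_1\subset V$. This is the usual proof that $H^m_c(V)=\mathbb R$: split the function into mean-zero pieces in finitely many overlapping coordinate cubes, and integrate in each cube.

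For each $s_0$, apply this with $V=\Sigma\setminus Z_{s_0}$ and with $K_0$ containing the slices $K_s$ for $s$ near $s_0$. For $s$ near $s_0$ we also have $K_1\cap Z_s=\emptyset$. A partition of unity in $s$ now gives a field $X=O(\varepsilon^2)$, tangent to $\Sigma$, with $\mathrm{div}_\mu X=Pw$. It is supported in a fixed compact subset of $((1,4)\times\Sigma)\setminus Z$.

On that subset,
$$\xi=dw+\gamma w\,dt=d_\Sigma\varphi_s+\gamma\varphi_s\,dt+O(\varepsilon)$$
is bounded away from zero. Lemma 6 gives $G=dt^2+h(t)+O(\varepsilon^2)$ such that $Aw$ is harmonic for $e^{2\rho}G$. Assertions 2 and 3 hold by construction.

**Step 5: curvature.** The last correction changes the Ricci tensor by $O(\varepsilon^2)$. On $J$ we have $-c'\ge\varepsilon^{15/8}$. So (3) gives, for large $L$ and a fixed $\delta_0>0$,
$$\mathrm{Ric}(\partial_t,\partial_t)\ge\varepsilon^{15/8},\qquad\big|\mathrm{Ric}(\partial_t,\cdot)|_{T\Sigma}\big|\le C\varepsilon,\qquad\mathrm{Ric}|_{T\Sigma}\ge\delta_0h_0 .$$
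Since $\varepsilon^2=o(\varepsilon^{15/8})$, the Ricci tensor is positive definite. ∎

**Assembling blocks.** We call $J\times\Sigma$ a *block*. We shall modify $g_c$ on a sequence of disjoint blocks, using paths from Lemma 4. For the $j$-th block we always take $L$ so large that the metric errors, and the $t$-derivative of $h_s$, have $C^2$ norm at most $1/j$.

Suppose the blocks tend to $t=+\infty$ and $c$ is capped. The resulting metric is smooth on $\mathbb R^n$ and has the form
$$e^{2\rho}\big(dt^2+H_{\tau(t)}+o(1)\big),\qquad \tau(t)\text{ bounded}.$$
The distance from $0$ is $(1+o(1))r(t)$, and the volume form is $1+o(1)$ times that of $g_c$. Hence the metric is complete, with asymptotic volume ratio $c_\infty^{n-1}$. It is bi-Lipschitz to Euclidean space, and its curvature is bounded by $Cr^{-2}$.

In Sections 5 and 6, fix a capped profile with
$$c=c_\infty+2t^{-1/2}\ \text{ for large }t,\qquad c_\infty=\theta^{1/(n-1)} .$$
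Let $k\ge1$ be the least integer with $\kappa_k>c_\infty$. Thus $k=1$ when $\theta<\theta_n:=\kappa_1^{n-1}$.

## 5. Proof of Theorem 1

Fix a regular $Y\in E_k$. For each $j>k$ choose a $\kappa_k$-path from $Y$ to $Y$ with $h_{5/2}=h_0$ and $\varphi_{5/2}\in E_j$. Assign it the interval
$$J_j=[L_j^{6/5},\,L_j^{6/5}+5L_j],$$
where $L_j$ increases rapidly.

Let $\lambda(t)$ be the path eigenvalue on these intervals and $\Lambda_k$ elsewhere. By (R2), choose a positive solution $A$ of (4) on $\mathbb R$ with $\gamma>0$. Apply Proposition 7 on every block. Its constants do not depend on $A$, so the $L_j$ can be chosen beforehand.

Put $u=Aw$ on the blocks and $u=AY$ elsewhere. This function is harmonic away from $0$ and bounded near $0$. It therefore extends harmonically to $\mathbb R^n$.

**Polynomial growth.** Take $L_j$ so large that $\int_{J_j}\lambda\,dt\le2^{-j}L_j^{6/5}$ and $|w|\le t$ on $J_j$. Then $\int_0^t\lambda\le(\Lambda_k+1)t$. Since $\gamma>0$, equation (5) gives
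$$\int_0^t\gamma^2\le\gamma(0)+(\Lambda_k+1)t .$$
By Cauchy–Schwarz, $|u|\le e^{Ct}$ for large $t$. As $r(t)\ge C^{-1}e^{c_\infty t}$ for $t\ge0$, the function $u$ has polynomial growth.

**Failure of doubling.** Let $t_j$ be the midpoint of $J_j$. Since $c<1$, we have $\gamma_+(t_j)\ge j$. For $L_j$ large, Proposition 7(3) gives
$$\max_{t=t_j+1}|u|\ge e^{j-1}\max_{t=t_j}|u| .$$
Fix $p$, and put $M(R)=\sup_{B(p,R)}|u|$ and $R_j=r(t_j)/2$. Since $r(t+1)\le e\,r(t)$, for large $j$ we have
$$B(p,R_j)\subset\{t\le t_j\},\qquad\{t\le t_j+1\}\subset B(p,6R_j).$$
The maximum principle gives
$$M(6R_j)/M(R_j)\to\infty. \tag{8}$$

**Failure of (A).** We use three standard facts:

* $I'=2D/r$, and $r^{1-n}\int_{b=r}|\nabla b|$ is constant [CM1];
* $b$ is comparable to $d(p,\cdot)$ [LY];
* the supremum of the subharmonic function $|\nabla u|^2$ on $B(p,R)$ is at most $C(n)$ times its mean on $B(p,2R)$ [LS].

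Since $r^{n-2}D(r)$ is nondecreasing, integrating $I'=2D/r$ over $[R,2R]$ gives
$$D(R)\le C\,I(2R). \tag{9}$$
For large $R$, these facts and $M(R)\to\infty$ give
$$I(R)\le C\,M(CR)^2,\qquad M(R)^2\le C\,D(CR)\le C'I(2CR).$$
If $U$ were bounded, then $(\log I)'=2U/r$ would make $I$ doubling. Then $M$ would be doubling for large $R$, contradicting (8).

**Failure of (B).** Since $I$ has polynomial growth, there are $C_1$ and $r_i\to\infty$ with $I(4r_i)\le C_1I(r_i)$. By (9) and the monotonicity of $I$, we get $U\le CC_1$ on $[r_i,2r_i]$. But $\sup_{(0,r_i]}U\to\infty$. ∎

## 6. Proof of Theorem 2

We now apply Proposition 7 to *decaying* solutions. We make a combination of Green functions decay at a high polynomial rate. Green's formula then forces an approximate linear relation on all harmonic functions of lower growth.

For $l\ge1$, let $A_l$ be a positive solution of (4) with $\lambda=\Lambda_l$ and $A_l'<0$. By (R1) and (R3),
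$$\lim_{t\to\infty}\frac{A_l'}{A_l}=-d_l,\qquad d_l=\frac{(n-2)c_\infty}2+\sqrt{\frac{(n-2)^2c_\infty^2}4+\Lambda_l}\ \ge l .$$
Put $A_0(t)=\int_t^\infty e^{-(n-2)\rho}$. By the maximum principle, every solution with $\lambda=\Lambda_l$ that tends to zero at $+\infty$ is a multiple of $A_l$. Let
$$N=\sum_{l<k}\dim E_l .$$

**Lemma 8.** *Let $g$ be a smooth metric on $\mathbb R^n$ with $\mathrm{Ric}>0$, equal to $g_c$ for $t\ge T$. Let $x_0,\dots,x_N$ be distinct points, and let $j\ge1$. Then there are $T'>T+1$, a unit vector $\alpha\in\mathbb R^{N+1}$, and a smooth metric $g'$ with $\mathrm{Ric}>0$, equal to $g$ outside $\{T<t<T'\}$, such that*
$$\Big|\sum_i\alpha_iu(x_i)\Big|\le\frac1j$$
*for every $u$ that is $g'$-harmonic and satisfies $|u|\le(1+|x|)^j$ on $\{|x|<e^{T'}\}$.*

*The modification consists of one block, with $L$ as large as we wish, and a perturbation of $e^{-2\rho}g$ that is exponentially small in $L$.*

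*Proof.* Increase $T$ so that the points lie in $\{|x|<e^{T-1}\}$, and so that $g=g_c$ and $c=c_\infty+2t^{-1/2}\le\kappa_k$ for $t\ge T-1$.

**Step 1: a potential with a regular leading term.** Let $\Gamma_i$ be the minimal Green function of $g$ with pole $x_i$. On $t\ge T$ it is bounded by a multiple of $A_0$, so
$$\Gamma_i=\sum_{l\ge0}A_l(t)Y_{i,l},\qquad Y_{i,l}\in E_l .$$
The conditions $\sum_i\alpha_iY_{i,l}=0$ for $l<k$ are $N$ linear equations in $N+1$ unknowns. Choose a unit solution $\alpha$.

Let $\chi_0(t)$ be a cutoff equal to $0$ for $t\le T-1$ and to $1$ for $t\ge T$. Choose a small $Y'\in E_k$ such that $Y=Y'+\sum_i\alpha_iY_{i,k}$ is regular. Put
$$v=\sum_i\alpha_i\Gamma_i+\chi_0A_kY' .$$
If $Y'$ is small enough, then
$$-\Delta_gv=\sum_i\alpha_i\delta_{x_i}+\nu,\qquad\int|\nu|(1+|x|)^j\,dV_g\le\frac1{2j}, \tag{10}$$
where $\nu$ is smooth and supported in $T-1\le t\le T$.

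For $l>k$ and $t\ge T$, the maximum principle gives $A_l(t)/A_l(T)\le A_{k+1}(t)/A_{k+1}(T)$. Since $d_{k+1}>d_k$, Parseval's identity and interior estimates give some $\delta\in(0,1)$ with
$$v=A_k(t)\big(Y+O(e^{-\delta t})\big)\qquad(t\ge T+1). \tag{11}$$
Also, $v$ has mean zero on every slice with $t\ge T$.

**Step 2: raising the degree.** Put $K=j+n+k$. Choose a $\kappa_k$-path from $Y$ to a regular $Y''\in E_K$, and let $J=[L,6L]$ with $L$ large. Extend the path eigenvalue $\lambda(t)$ by constants outside $J$.

Let $A$ be a positive solution of (4) with $\gamma<0$ and $A(L)=A_k(L)$. For $t\ge4L$ it tends to zero by (R3), so it is a multiple of $A_K$. Proposition 7 supplies a metric and a harmonic function $Aw$ on the block. We must join $Aw$ to $v$.

On $[L,3L]$ we have $\lambda=\Lambda_k$. By (R1) and (R3), both $\gamma$ and $\gamma_k=A_k'/A_k$ are within $C/L$ of $\gamma_-$ there. Their difference satisfies
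$$(\gamma-\gamma_k)'=-(\gamma+\gamma_k+a)(\gamma-\gamma_k),\qquad-(\gamma+\gamma_k+a)\ge1 .$$
Integrating backward from $3L$ gives $A/A_k=1+O(e^{-L})$ on $[L,L+1]$. By (11), on that interval
$$v=A(Y+\phi),\qquad\phi=O(e^{-\delta L}),\qquad\int_\Sigma\phi\,d\mu=0 .$$

Fix a cutoff $\chi_1$ equal to $1$ on $(-\infty,\frac13]$ and to $0$ on $[\frac23,\infty)$. Define
$$\tilde v=\begin{cases}v,&t\le L,\\ A\,(Y+\chi_1(t-L)\phi),&L\le t\le L+1,\\ Aw,&L+1\le t\le6L,\\ AY'',&t\ge6L.\end{cases}$$
The only new error in the Laplace equation is supported in $L<t<L+1$. There the right side of (2) equals $AF$, where $F=O(e^{-\delta L})$ has mean zero on each slice.

Apply Lemma 6 on this strip with $X=\nabla_{h_0}\Delta_{h_0}^{-1}F$. Its hypothesis on $\xi$ holds because $Y$ is regular and $|\gamma|$ is bounded below. The correction changes the Ricci tensor by $O(e^{-\delta L})$. On the strip, $\mathrm{Ric}_{g_c}\ge C^{-1}L^{-3/2}(dt^2+h_0)$, so positivity persists for large $L$.

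Fix such an $L$ and call the resulting metric $g'$. Then (10) holds for $g'$ and $\tilde v$.

**Step 3: Green's formula.** Let $R>6L$. Suppose $u$ is $g'$-harmonic with $|u|\le(1+|x|)^j$ on $\{|x|<e^{R+2}\}$. Pairing $\Delta u=0$ with $\chi_1(t-R)\tilde v$ gives
$$\sum_i\alpha_iu(x_i)+\int\nu u=\int_{R\le t\le R+1}u\,\Delta_{g'}\big(\chi_1(t-R)\tilde v\big).$$
The right side is at most $Ce^{jR}e^{(n-2)\rho(R)}A_K(R)$ in absolute value, with $C$ independent of $u$ and $R$. This tends to zero, because $\rho(R)\le R$ and $d_K\ge K>j+n-2$. Choose $R$ so that it is at most $1/(2j)$, and put $T'=R+2$. ∎

*Proof of Theorem 2.* Take a countable dense subset of $\mathbb R^n$. List its $(N+1)$-tuples of distinct points so that each tuple occurs infinitely often.

Starting from $g_c$, apply Lemma 8 successively. At stage $j$, use the $j$-th tuple and take for $T$ the previous $T'$. The metrics stabilize on compact sets. Their limit is complete, has $\mathrm{Ric}>0$, and has asymptotic volume ratio $\theta$.

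Fix a tuple $(x_0,\dots,x_N)$. Along a subsequence of the stages at which it occurs, the unit vectors converge to a unit vector $\alpha$.

Let $u\in\mathcal H$. Since $d(0,x)\le C(1+|x|)$, a nonzero multiple of $u$ is bounded by $(1+|x|)^j$ for all large $j$. Lemma 8 therefore gives
$$\sum_i\alpha_iu(x_i)=0\qquad\text{for every }u\in\mathcal H .$$

If $\mathcal H$ contained $N+1$ linearly independent functions, their restrictions to the dense set would be independent. Their evaluation matrix at some listed tuple would then be invertible, contradicting this relation. Hence $\dim\mathcal H\le N$.

If $\theta<\theta_n$, then $k=1$ and $N=1$, so $\mathcal H$ consists of the constants. ∎

## 7. Proof of Theorem 3

Here the blocks accumulate at $t=-\infty$. For each $k\ge2$ choose a regular $Y_k\in E_k$ with $|Y_k|\le1$. Take the $\kappa_k$-path from $Y_{k+1}$ to $Y_k$ given by Lemma 4, and assign it the interval $J_k=[-6L_k,-L_k]$.

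Choose the $L_k$, with $L_{k+1}>7L_k$, so large that:

* Proposition 7 applies, with metric errors at most $1/k$ and with $|w|\le|t|$ on $J_k$;
* $\int_{J_k}|t|^{-3/2}dt<\kappa_k-\kappa_{k-1}$.

These choices can be made before choosing $c$ and $A$, because the constants in Proposition 7 do not depend on them.

Define $c$ on $J_k$ by $c(-6L_k)=\kappa_k$ and $c'=-|t|^{-3/2}$. Then $\kappa_{k-1}<c\le\kappa_k$ on $J_k$, so $c$ extends to a profile.

Let $\lambda(t)$ be the path eigenvalue on each $J_k$, extended by constants on the complementary intervals. Choose a positive solution $A$ of (4) with $\gamma>0$, and apply Proposition 7 on every block. We obtain a metric $g$ with $\mathrm{Ric}>0$ on $\mathbb R\times\Sigma$ and a nonzero harmonic function $u$. It equals $Aw$ on the blocks and the appropriate $AY_k$ elsewhere.

**The origin is regular.** As $t\to-\infty$ we have $\tau_k\to0$ and $c\to1$. Hence $e^\rho/r\to1$ and
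$$g=(1+o(1))(dr^2+r^2h_0).$$
In the coordinates $y=r\omega$, the metric extends continuously to $\mathbb R^n$ and equals the Euclidean inner product at $0$. Thus every tangent cone is $\mathbb R^n$, and $d(0,y)\sim r$ as $y\to0$.

**The space is a noncollapsed limit.** Choose a capped profile $c_k$ equal to $c$ on $[-6L_k-1,\infty)$, and insert only the blocks $J_2,\dots,J_k$. This gives a complete smooth metric $g_k$ with $\mathrm{Ric}>0$, equal to $g$ for $t\ge-6L_k$.

The remaining region has diameter at most $Ce^{\rho(-6L_k)}\to0$ in both metrics. So $g_k\to g$ in the pointed Gromov–Hausdorff sense. All the $g_k$ have the same positive asymptotic volume ratio, so the sequence is noncollapsed by Bishop–Gromov. The limit, with its Hausdorff measure, is a noncollapsed $\mathrm{RCD}(0,n)$ space [DG].

**The function vanishes to infinite order.** By Lemma 4, $\lambda(t)\to\infty$ as $t\to-\infty$. Fix $N>0$, and suppose $\lambda\ge N^2+nN$ on $[t-1,t]$. By (5), $\gamma'\ge N$ at every point of this interval where $0<\gamma\le N$. Hence $\gamma(t)\ge N$.

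So $\gamma\to\infty$ as $t\to-\infty$, and $A(t)\le C_Ne^{Nt}$ for $t\le0$ and every $N$. Near $-\infty$ we have $|u|\le|t|A(t)$ and $r(t)\ge e^t$. Therefore $|u|\le C_Nr^N$ near the origin, for every $N$.

Finally, in the coordinates $y$, the function $u$ is a bounded solution of a uniformly elliptic divergence-form equation in a punctured ball. A point has zero capacity, so $u\in W^{1,2}_{\mathrm{loc}}$ and $u$ is weakly harmonic across $0$. ∎
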